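\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,slashed}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Hy}{\mathcal{H}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\les}{\lesssim}
\newcommand{\p}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\uD}{\underline{D}}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}
\title{Dispersion for massive Maxwell-Klein-Gordon equations with large data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every finite energy solution of the massive Maxwell-Klein-Gordon system on $\R^{3+1}$ disperses. The scalar field obeys the global bound $\|\phi\|_{L^q_tL^6_x}\le C\E^{1/2}$, where $\E$ is the energy and $q,C$ are absolute constants, and it tends to zero in $L^p$ for $2<p\le6$. No smallness, symmetry or weighted bound is assumed. The proof combines a family of anisotropic monotonicity formulas with a covering argument. For the data of Fang, Wang and Yang, with a large Maxwell field and a small scalar field, we also remove the loss in their pointwise estimates. This gives the optimal rate $t^{-3/2}$ and an asymptotic profile without bounds on further derivatives.
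\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the long time behavior of a massive charged scalar field coupled to an electromagnetic field on $\R^{3+1}$, with metric $\bm=\operatorname{diag}(-1,1,1,1)$. For a real 1-form $A$ put $D_\mu=\p_\mu+iA_\mu$ and $F=dA$. With unit mass, the equations are
\begin{equation}\label{mkg}\tag{mMKG}
\p^\nu F_{\mu\nu}=J_\mu:=\Im(\phi\,\overline{D_\mu\phi}),\qquad D^\mu D_\mu\phi=\phi .
\end{equation}
The electric and magnetic fields are $E_j=F_{0j}$ and $H_j={}^\star F_{0j}$, and $E=E^{df}+E^{cf}$ is the splitting into divergence free and curl free parts. Data $(E,H,\phi_0,\phi_1)$ for $(E,H,\phi,D_0\phi)$ are admissible if $\operatorname{div}E=\Im(\phi_0\overline{\phi_1})$ and $\operatorname{div}H=0$. The conserved energy is
\[
\E=\frac12\int_{\R^3}\Big(|E|^2+|H|^2+\sum_{\mu}|D_\mu\phi|^2+|\phi|^2\Big)dx .
\]

Global existence for large data is due to Eardley-Moncrief \cite{EM} and, in the energy class, to Klainerman-Machedon \cite{KM} and Selberg-Tesfahun \cite{ST}. When the mass is zero, large localized solutions decay pointwise, by Yang-Yu \cite{YY} and Wei-Yang-Yu \cite{WYY}. Those proofs rely on conformal invariance, which the mass destroys.

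For positive mass the known pointwise results are perturbative. Psarelli \cite{Ps} treated small, essentially compactly supported data, and Klainerman-Wang-Yang \cite{KWY} treated the exterior of a light cone. Fang-Wang-Yang \cite{FWY} allowed an arbitrarily large Maxwell field. For a scalar field of small size $\ve_0$ they proved
\[
|\phi|\les\ve_0\,t^{-3/2}\tau^{\delta},\qquad \tau=\sqrt{t^2-|x|^2},
\]
inside a light cone, where $\delta>0$ and $\ve_0$ depends on $\delta$. Chen \cite{Chen} then found precise asymptotics for small data in the Lorenz gauge, using more derivatives.

For a large scalar field, the closest result we know is that of Glassey-Strauss \cite{GS}, who adapted the multiplier of Morawetz \cite{Mo} to show that there are no lumps. An estimate of that kind is tied to one world line. It does not prevent the field from concentrating again and again at different places.

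We exclude such behavior for all solutions, and we remove the factor $\tau^\delta$ from the theorem of \cite{FWY}.

\begin{theorem}\label{thm1}
\emph{(1)} There are absolute constants $q,C<\infty$ such that every finite energy solution of \eqref{mkg} satisfies
\[
\|\phi\|_{L^q_t(\R;L^6_x)}\le C\E^{1/2},\qquad \lim_{|t|\to\infty}\|\phi(t)\|_{L^p}=0\quad(2<p\le6).
\]
\emph{(2)} Under the hypotheses of \cite{FWY}, $\|\phi(t)\|_{L^\infty}\les\ve_0t^{-3/2}$, and this rate is optimal.
\end{theorem}

The full statements are Theorems \ref{large} and \ref{sharp} in Section \ref{results}.

\subsection{The scheme of reduction}
The proof of part (1) uses conservation laws only. It needs no gauge and no perturbation theory.

{\bf Step 1.} {\it Reduction to a counting problem.}

Normalize $\E=1$. Whenever $\|\phi(t)\|_{L^6}\ge\eta$, the field concentrates near some point. It suffices to bound, by a power of $1/\eta$, the number of such points whose times are at least one unit apart. For Schr\"odinger equations, spacetime bounds of this kind come from interaction Morawetz estimates \cite{CKSTT}. For gases they come from Serre's inequality for divergence free positive semidefinite tensors \cite{Se}. The Maxwell stress tensor has a negative eigenvalue, and we work with a weaker positivity.

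{\bf Step 2.} {\it A family of monotone densities.}

To each metric $g=\kappa^2dt'^2+|dx'|^2$, where $(t',x')$ are Lorentz coordinates, we attach a density $\Phi_g(o,r)$ which increases with $r$ up to a small error. For the Euclidean metric this is a version of Nakanishi's Morawetz estimate \cite{Na}, written like the monotonicity formula for varifolds \cite{Al}. At a concentration point all these densities are at least $c\eta^{42}$.

{\bf Step 3.} {\it Changing the metric.}

Where a density is almost constant in $r$, a boost and a change of $\kappa$ make $\kappa^{-1/4}\Phi_g$ much smaller. So at each stage either the density drops or the metric can be improved, and a covering argument gives the count. The dichotomy is modeled on the quantitative stratification of Cheeger-Naber \cite{CN} and Naber-Valtorta \cite{NV}. The change of metric is the main new ingredient.

\subsection{Strategy of the proof of the sharp decay}
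Part (2) starts from the energy estimates of \cite{FWY}. Klainerman's ordinary differential equation along rays \cite{Kl} needs the hyperbolic Laplacian of $\phi$ in $L^\infty$, which those estimates do not control well enough. We average the equation over hyperbolic balls of radius $\tau^{-1/2}$, as in the wave packet method of Ifrim-Tataru \cite{IT}, in a gauge adapted to a single ray. Near the light cone, the Klein-Gordon equation supplies a power of $\tau/t$ that absorbs the loss.

\subsection{Remarks on the scope}
{\bf (i)} The statement one would most like is the rate $t^{-3/2}$ for all smooth localized data, however large. We do not prove it, and to our knowledge it remains open. Our exponent $q$ is very large and presumably far from optimal.

{\bf (ii)} In the energy class the range $2<p\le6$ is optimal, and the convergence has no rate. Indeed, real solutions of the free Klein-Gordon equation solve \eqref{mkg} with $A=0$. For them, a rate would contradict time translation invariance and the uniform boundedness principle.

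{\bf (iii)} The proof of \eqref{str} below also applies to smooth Yang-Mills-Higgs fields with a compact gauge group and a pure mass potential.

\section{Set-up and main results}

\subsection{Decomposition of tensor fields}
Write $z=(t,x)$. The Euclidean metric is $g_0$, with norm $|z|$. In Lorentz coordinates $(t',x')$, a symmetric tensor $M^{\mu\nu}$ has the parts
\[
a=M^{00},\quad P=(M^{0j})_{j},\quad b=\sum_jM^{jj},\quad M_\omega=b-M^{jk}\omega_j\omega_k\quad(\omega\in\mathbb S^2).
\]
We call $M$ \emph{weakly positive} if, in all Lorentz coordinates,
\[
a,b\ge0,\qquad |P|^2\le ab,\qquad M_\omega\ge0\ \text{ for all }\omega .
\]
These tensors form a convex cone containing the positive semidefinite ones. The last condition puts the eigenvalues of $(M^{jk})$ in $[-b,b]$.

Let $\G$ be the set of metrics $g=\kappa^2dt'^2+|dx'|^2$ with $0<\kappa\le1$. The balls of $g$ are denoted by $B_g(o,r)$. Let $\Gamma=\Gamma(g)$ be the least number with $\Gamma^{-1}|z|\le|z|_g\le\Gamma|z|$ for all $z$. If $\p_{t'}=\gamma(1,v)$, testing on the coordinate axes gives
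\begin{equation}\label{gam}
\kappa^{-1}\le\Gamma,\qquad\gamma\le\Gamma .
\end{equation}

Let $M$ be weakly positive. Its components in a $g$-orthonormal basis are bounded by $\tr_gM=\kappa^2a+b$. For a $g$-unit vector $\xi=(t',x')$ with $x'=|x'|\omega$, define
\begin{align*}
\Q(M,\xi)&=\tr_gM-M^{\mu\nu}(g\xi)_\mu(g\xi)_\nu\\
&=\kappa^2\big(t'^2b-2t'x'\cdot P+|x'|^2a\big)+|x'|^2M_\omega .
\end{align*}
The first term on the second line is at least the smaller eigenvalue of the $2\times2$ matrix with diagonal entries $b,\kappa^2a$ and off-diagonal entry $\kappa|P|$. Hence
\begin{equation}\label{det}
\Q(M,\xi)\ge0,\qquad \kappa^2(ab-|P|^2)\le\Q(M,\xi)\,\tr_gM .
\end{equation}

\subsection{The basic energy identities}
Let $\T[F]_{\mu\nu}=F_{\mu\alpha}F_\nu{}^\alpha-\frac14\bm_{\mu\nu}F_{\alpha\beta}F^{\alpha\beta}$, and put
\[
\Theta_{\mu\nu}=\T[F]_{\mu\nu}+\Re(\overline{D_\mu\phi}\,D_\nu\phi).
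\]
In any Lorentz coordinates, with $e=\frac12(|E|^2+|H|^2)$, the Maxwell part has $a=b=e$, $|P|\le e$ and $\T[F]_\omega=(E\cdot\omega)^2+(H\cdot\omega)^2$. The scalar part is positive semidefinite. So $\Theta$ is weakly positive.

The scalar equation gives
\begin{equation}\label{trace}
\bm_{\mu\nu}\Theta^{\mu\nu}=\tfrac12\Box|\phi|^2-|\phi|^2 .
\end{equation}
The conserved energy momentum tensor is therefore $\Theta-\frac14\bm\,\Box|\phi|^2$. Thus, for every smooth compactly supported 1-form $X$,
\begin{equation}\label{id}
\iint\Theta^{\mu\nu}\p_\mu X_\nu=\frac14\iint|\phi|^2\,\Box(\p^\nu X_\nu).
\end{equation}
By the dominant energy condition, on any spacelike graph $t=f(x)$,
\begin{equation}\label{flux}
\frac12\int\Big(\sum_j|D_j\phi+\p_jf\,D_0\phi|^2+(1-|\nabla f|^2)|D_0\phi|^2+|\phi|^2\Big)dx\le\E .
\end{equation}
We often use Kato's inequality $|V|\phi||\le|D_V\phi|$ for vector fields $V$.

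\subsection{Main results}\label{results}
A finite energy solution means either a smooth solution on $\R^{3+1}$ with $\E<\infty$, or one of the global solutions of \cite[Theorem 2.1]{ST}. As stated after that theorem, the latter are limits of smooth solutions, with $(\phi,\p_t\phi,E,H)$ converging in $H^1\times L^2\times L^2\times L^2$ locally uniformly in time.

\begin{theorem}\label{large}
There are absolute constants $q,C<\infty$ such that every finite energy solution of \eqref{mkg} satisfies
\begin{equation}\label{str}
\Big(\sum_{n\in\mathbb Z}\ \sup_{n\le t\le n+1}\|\phi(t)\|_{L^6}^q\Big)^{1/q}\le C\E^{1/2}.
\end{equation}
As $|t|\to\infty$, we have $\|\phi(t)\|_{L^p}\to0$ for $2<p\le6$ and $\|E^{cf}(t)\|_{L^2}\to0$. If the solution is smooth, then also $\||\nabla|^{-1}F(t)\|_{L^6}\to0$.
\end{theorem}

For the pointwise result we use the setting of \cite{FWY}. Let $r=|x|$, $L=\p_t+\p_r$ and $\underline L=\p_t-\p_r$, and let $\slashed D$ be the angular part of $D$. Let $\Omega$ stand for the generators of the Lorentz group, among them $\Omega_{0j}=t\p_j+x_j\p_t$. Let $Z$ stand for these together with the $\p_\mu$. Put
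\[
\Hy_\tau=\{t^2-r^2=\tau^2,\ t-r\ge1\},\qquad \D^+=\bigcup_{\tau\ge\sqrt3}\Hy_\tau\supset\{t\ge2,\ t-r\ge1\}.
\]
With $Y=t/\tau$ and $\uD_j=t^{-1}D_{\Omega_{0j}}$, the energy of a scalar field $f$ on $\Hy_\tau$ is
\[
\E[f](\tau)=\frac12\int_{\Hy_\tau}\big(|\uD f|^2+Y^{-2}|D_0f|^2+|f|^2\big)dx .
\]
Let $|{}^\natural F|$ be the size of $F$ in an orthonormal frame adapted to $\Hy_\tau$.

Fix $1<\gamma_0<2$ and $\mathcal M_0\ge1$. Consider smooth admissible data on $\{t=2\}$ with
\begin{equation}\label{data}
\begin{split}
&\sum_{l\le2}\int(1+r)^{\gamma_0+2l}\big(|\nabla^lE^{df}|^2+|\nabla^lH|^2\big)dx\le\mathcal M_0^2,\\
&\sum_{l\le2}\int(1+r)^{\gamma_0+2l}\big(|\bar D^{l+1}\phi_0|^2+|\bar D^l\phi_1|^2+|\bar D^l\phi_0|^2\big)dx\le\ve_0^2,
\end{split}
\end{equation}
where $\bar D$ is the spatial part of $D$. We quote the following from \cite[Theorems 2 and 3, Lemma 1 and Section 4.2]{FWY}, with $\delta=1/48$. There is $\ve_0=\ve_0(\mathcal M_0,\gamma_0)>0$ such that the solution is global to the future, satisfies $|\phi|\les\ve_0r^{-3/2}$ in $\{t\ge2,\ t-r\le1\}$, and in $\D^+$ satisfies
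\begin{equation}\label{fwy}
\E[D_Z^k\phi](\tau)\les\ve_0^2\tau^{2\delta}\quad(k\le2),\qquad|{}^\natural F|\les(t\tau)^{-1},\qquad|F|\les\tau^{-2}.
\end{equation}
Here $|F|$ refers to Cartesian components, and the constants depend on $\mathcal M_0$ and $\gamma_0$.

\begin{theorem}\label{sharp}
Assume \eqref{data} with this $\ve_0$.
\begin{itemize}
\item[(1)] In $\D^+$,
\[
|\phi|+|D_L\phi|+|\slashed D\phi|+\frac\tau t|D_{\underline L}\phi|\les\ve_0\,t^{-3/2}\Big(\frac\tau t\Big)^{1/4}.
\]
In particular $\|\phi(t)\|_{L^\infty}\les\ve_0t^{-3/2}$ for $t\ge2$.
\item[(2)] For $y$ on the unit hyperboloid $\mathbb H^3$, put $\tau_1=25(y^0)^{12}$ and $\vartheta=\int_{\tau_1}^\tau A_\mu(sy)y^\mu ds$. There are continuous functions $a_\pm(y)$ with $|a_\pm|\les\ve_0(y^0)^{-7/4}$ such that, for $\tau\ge\tau_1$,
\[
\big|\tau^{3/2}e^{i\vartheta}\phi(\tau y)-a_+(y)e^{i\tau}-a_-(y)e^{-i\tau}\big|\les\ve_0\,y^0\,\tau^{-11/48}.
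\]
\item[(3)] Unless $\phi$ vanishes identically in $\D^+$, we have $(a_+,a_-)\not\equiv0$, and hence $\limsup_{t\to\infty}t^{3/2}\|\phi(t)\|_{L^\infty}>0$.
\end{itemize}
\end{theorem}

For small data with more derivatives, \cite{Chen} obtains a better remainder than (2) and identifies the logarithmic growth of the phase.

\section{Preliminary results}\label{prelim}

In this section and the next, the solution is smooth, constants are absolute, and $r$ denotes a radius. The facts \eqref{trace}--\eqref{flux}, weak positivity and Kato's inequality are unaffected if $\phi$ and $F$ are multiplied by a constant while $D$ is kept. So we assume $\E=1$. In the Maxwell equation this only puts a constant in front of $J$. The function $|\phi(t)|$ is then bounded in $H^1$, and
\begin{equation}\label{mass}
\iint_{B_g(o,r)}|\phi|^2\les\Gamma r .
\end{equation}

\subsection{The monotonicity formula}
Fix a smooth nonincreasing function $\chi$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $g\in\G$ define
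\[
\Phi_g(o,r)=\frac1r\iint\chi\Big(\frac{|z-o|_g}{r}\Big)\tr_g\Theta .
\]
Since $\int\tr_{g_0}\Theta\,dx\le2$, we have $\Phi_{g_0}\le8$. Given $g$ and $o$, write
\[
h(z)=|z-o|_g,\qquad \Q(z)=\Q\big(\Theta(z),(z-o)/h\big).
\]

\begin{lemma}\label{mono}
For $0<r_1\le r_2$,
\[
\Phi_g(o,r_1)+\iint_{2r_1\le h\le r_2}\frac{\Q}{h}\le\Phi_g(o,r_2)+C\Gamma r_1^{-2}.
\]
\end{lemma}

\begin{proof}
Use \eqref{id} with $X=\chi(s)\,d(h^2/2)$, where $s=h/r$. Then
\[
\Theta^{\mu\nu}\p_\mu X_\nu=(\chi+s\chi')\tr_g\Theta-s\chi'\Q .
\]
Computing in the coordinates of $g$ and using $\kappa\le1$, we get $|\Box\p^\nu X_\nu|\les r^{-2}$. By \eqref{mass},
\[
\p_r\Phi_g(o,r)=-r^{-2}\iint(\chi+s\chi')\tr_g\Theta=r^{-2}\iint(-s\chi')\Q+O(\Gamma r^{-3}).
\]
Now integrate in $r$. The resulting weight $\int_{r_1}^{r_2}r^{-2}(-s\chi')\,dr=h^{-1}\int_{h/r_2}^{h/r_1}(-s\chi')\,ds$ is nonnegative, and it is at least $h^{-1}$ when $2r_1\le h\le r_2$.
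\end{proof}

\subsection{A lower bound for the density}
For $g\in\G$ with $\p_{t'}=\gamma(1,v)$, write $v=|v|\omega$ with $|\omega|=1$. Put
\[
U=(1,v),\qquad V=(|v|,\omega).
\]
The next lemma is a localized Morawetz estimate, uniform in the velocity $v$.

\begin{lemma}\label{mor}
If $0<\varrho\le r/(4\Gamma)$, then
\[
\frac1\varrho\iint_{|z-o|\le\varrho}\big(|D_V\phi|^2+\T[F](U,U)\big)\les\Phi_g(o,r)+\frac\Gamma r .
\]
\end{lemma}

\begin{proof}
Take $o=0$ and work in the coordinates of $g$. Let $\nu=2\gamma\varrho$, so that $\nu\le r$ by \eqref{gam}. Put
\[
n=(\nu^2+|x'|^2)^{1/2},\qquad\zeta=\chi(4\kappa|t'|/r)\,\chi(4|x'|/r),\qquad X=\zeta\,dn .
\]
The cutoff $\zeta$ equals $1$ on $B_g(0,r/4)$ and is supported in $B_g(0,r)$. Weak positivity gives
\[
\Theta^{\mu\nu}\p_\mu X_\nu=\zeta n^{-3}\big(\nu^2b+|x'|^2\Theta_{x'/|x'|}\big)+O(r^{-1}\tr_g\Theta).
\]
Since $n$ does not depend on $t'$, and the spatial derivatives of $\zeta$ are supported where $|x'|\approx r$,
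\[
\Box\p^\mu X_\mu=\zeta\Delta^2n+O(r^{-2}|x'|^{-1}),\qquad\Delta^2n=-15\nu^4n^{-7}\le0 .
\]
Now $|x'|\ge|x-vt|$. Hardy's inequality on each slice of constant $t$ therefore gives $\iint_{B_g(0,r)}|\phi|^2/|x'|\les\Gamma r$. So \eqref{id} yields
\[
\nu^{-1}\iint_{|x'|\le\nu}\zeta\,b\les\Phi_g(0,r)+\Gamma/r .
\]
On the ball $|z|\le\varrho$ we have $\zeta=1$ and $|x'|\le\nu$. Finally, $\gamma V$ is a unit vector orthogonal to $\p_{t'}=\gamma U$, so $b\ge\gamma^2(|D_V\phi|^2+\T[F](U,U))$.
\end{proof}

\begin{lemma}\label{low}
Let $0<\eta\le1$ and $\mu=c\eta^{42}$, where $c>0$ is any sufficiently small absolute constant. If $\|\phi(t_*)\|_{L^6}\ge\eta$, there is a point $z_*=(t_*,x_*)$ such that
\[
\Phi_g(z_*,r)\ge\mu\qquad\text{for all }g\in\G\text{ and }r\ge\Gamma(g)\mu^{-2}.
\]
\end{lemma}

\begin{proof}
Let $f=|\phi(t_*)|$, let $f_{x,\lambda}$ be its mean over $B(x,\lambda)$, and put $I=\sup_{x,\lambda}\lambda^{1/2}f_{x,\lambda}$. With $\mathrm M$ the maximal function,
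\[
f(x)\le f_{x,\lambda}+C\lambda\,\mathrm M|\nabla f|(x).
\]
Optimizing in $\lambda$ as in \cite{He} gives $f^6\les I^4(\mathrm M|\nabla f|)^2$, and hence $\eta^6\les I^4$. So there are $x_*$ and $\lambda$ with
\[
\lambda^{1/2}f_{x_*,\lambda}\ge\beta:=c_1\eta^{3/2}.
\]
Since $\|f\|_{L^2}\les1$, we have $\lambda\les\beta^{-1}$. The time derivative of the mean of $|\phi|$ over $B(x_*,\lambda)$ is $O(\lambda^{-3/2})$. Consequently
\[
\iint_{\mathcal C}|\phi|\gtrsim\beta^2\lambda^{7/2},\qquad\mathcal C=\{|t-t_*|\le c_2\beta\lambda,\ |x-x_*|\le\lambda\}.
\]

Given $g$ and $k\ge1$, let $\mathcal C'=\mathcal C+[0,k\lambda]V$. Its volume is $\les k\lambda^4$. As $V$ is tangent to the hyperplanes $t-v\cdot x=\text{const}$, the function $t-v\cdot x$ varies by $O(\lambda)$ on $\mathcal C'$. Applying \eqref{flux} and Sobolev's inequality on each of these hyperplanes gives $\iint_{\mathcal C'}|\phi|^6\les\lambda$.

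For $0\le s\le k\lambda$ we have
\[
|\phi(z)|\le|\phi(z+sV)|+\int_0^{k\lambda}|D_V\phi(z+s'V)|\,ds'.
\]
Average this in $s$ and integrate over $z\in\mathcal C$. Each line parallel to $V$ meets $\mathcal C$ in a parameter interval of length at most $2\lambda$. By H\"older's inequality,
\[
\beta^2\lambda^{7/2}\les k^{-1}\iint_{\mathcal C'}|\phi|+\lambda\iint_{\mathcal C'}|D_V\phi|
\les k^{-1/6}\lambda^{7/2}+k^{1/2}\lambda^3\|D_V\phi\|_{L^2(\mathcal C')}.
\]
Taking $k=C\beta^{-12}$ absorbs the first term and leaves
\[
(k\lambda)^{-1}\iint_{\mathcal C'}|D_V\phi|^2\gtrsim\beta^{28}\approx\eta^{42}.
\]
The set $\mathcal C'$ lies in a ball about $z_*$ of radius $\varrho\approx k\lambda\les\beta^{-13}$. For small $c$ we have $\varrho\le r/(4\Gamma)$ and $\Gamma/r\le\mu^2$. Lemma \ref{mor} completes the proof.
\end{proof}

\subsection{Changing the metric}
The following lemma is pure linear algebra. The parts $a,b,P$ refer to the coordinates of $g$, and $\kappa'$ is the parameter of $g'$.

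\begin{lemma}\label{shape}
Let $g\in\G$ and $K\ge2$. Let $M$ be weakly positive, with
\[
b\le a,\qquad\tr_gM\le1,\qquad\kappa^2(ab-|P|^2)\le K^{-18}.
\]
Then there are $g'\in\G$ and $1\le\Lambda\les K^7$ such that $\Lambda^{-1}|z|_g\le|z|_{g'}\les K^5|z|_g$ for all $z$, and
\[
(\kappa/\kappa')^{1/4}\,\Lambda\,\tr_{g'}M\les K^{-1/4}.
\]
\end{lemma}

\begin{proof}
{\bf Case 1:} $\kappa^2a\le K^{-2}$. Keep the coordinates, and take $\kappa'=\min(1,K\kappa)$ and $\Lambda=1$. If $K\kappa\le1$, then $\tr_{g'}M\le2$. Otherwise $\tr_{g'}M\le2a\le2(K\kappa)^{-2}\le2(K\kappa)^{-1/4}$. Either way the claim holds.

{\bf Case 2:} $\kappa^2a>K^{-2}$. Let $w_0=P/a$. Then
\[
|w_0|^2\le b/a\le\min(1,K^2\kappa^2),\qquad0\le b-a|w_0|^2\le K^{-16}.
\]
Boost by the velocity $w=(1-K^{-8})w_0=|w|\omega$. Its Lorentz factor $\gamma$ satisfies $\gamma\le K^4$ and $\gamma^{-2}\ge1-|w_0|^2$. Since $a|w_0|^2\le b\le1$,
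\[
\sigma:=b-2w\cdot P+|w|^2a=b-a|w_0|^2+a|w-w_0|^2\le2K^{-16}.
\]
Let $a',b'$ be the parts of $M$ in the boosted coordinates. Then
\[
b'=M_\omega+\gamma^2(\sigma-M_\omega)\le\gamma^2\sigma .
\]
The Minkowski trace is invariant, so
\[
a'-b'=a-b\le a(1-|w_0|^2)\le\kappa^{-2}\gamma^{-2}.
\]
Define $g'$ in the boosted coordinates with $\kappa'=K^{-2}\kappa$. We obtain
\[
\gamma\tr_{g'}M=\gamma(1+\kappa'^2)b'+\gamma\kappa'^2(a'-b')\le4\gamma^3K^{-16}+K^{-4}\le5K^{-4}.
\]
In the variables $(\kappa t',x')$, the boost and its inverse have norm $\les\gamma K$, because $|w|\le K\kappa$. So we may take $\Lambda=C\gamma K^3$. The quantity to be estimated is then $\les K^{1/2}K^3K^{-4}=K^{-1/2}$.
\end{proof}

\begin{prop}\label{key}
There is an absolute constant $K_0\ge2$ with the following property. Let $g\in\G$, $K\ge K_0$ and $\Phi_*>0$. Let $R=|z_*-o|_g>0$ and $\rho=K^{-18}R$. Suppose that
\begin{equation}\label{hyp}
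\Phi_g(z_*,\rho)\le2\Phi_*,\qquad\iint_{B_g(z_*,R/2)}\frac\Q h\le K^{-36}\Phi_*,\qquad\Gamma\rho^{-2}\le K^{-18}\Phi_* ,
\end{equation}
where $\Q$ and $h$ are centered at $o$. Then there are $g'\in\G$ and $r'\ge K^{-26}R$ such that $K^{-8}|z|_g\le|z|_{g'}\le K^8|z|_g$ for all $z$, and
\[
\kappa'^{-1/4}\,\Phi_{g'}(z,r')\le K^{-1/5}\kappa^{-1/4}\Phi_*\qquad\text{whenever }|z-z_*|_{g'}\le r'.
\]
\end{prop}

\begin{proof}
The tensor
\[
M=\rho^{-1}\iint\chi(|z-z_*|_g/\rho)\,\Theta
\]
is weakly positive, and $\tr_gM\le2\Phi_*$. On the support of the cutoff, $(z-o)/h$ differs from $\xi=(z_*-o)/R$ by $O(K^{-18})$ in the $g$-norm. Thus $\Q(\Theta(z),\xi)\le\Q(z)+CK^{-18}\tr_g\Theta$ there, and
\[
\Q(M,\xi)\les(R/\rho)K^{-36}\Phi_*+K^{-18}\Phi_*\les K^{-18}\Phi_* .
\]
By \eqref{trace}, an integration by parts and \eqref{mass}, the parts of $M$ satisfy
\[
b-a\le C\Gamma\rho^{-2}\le CK^{-18}\Phi_* .
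\]
Put $\tilde M=M+(b-a)_+\,\p_{t'}\otimes\p_{t'}$. By \eqref{det}, the tensor $\tilde M/(C\Phi_*)$ satisfies the hypotheses of Lemma \ref{shape}. Let $g'$ and $\Lambda$ be given by that lemma, and put $r'=\rho/(3\Lambda)$.

If $|z-z_*|_{g'}\le r'$, then $B_{g'}(z,2r')\subset B_g(z_*,\rho)$. As $\tr_{g'}\Theta\ge0$,
\[
\Phi_{g'}(z,r')\le3\Lambda\tr_{g'}M\le3\Lambda\tr_{g'}\tilde M\les K^{-1/4}(\kappa'/\kappa)^{1/4}\Phi_* .
\]
A large $K_0$ absorbs all the constants.
\end{proof}

\section{Proof of Theorem \ref{large}}

\subsection{Counting the concentration points}
Fix $0<\eta\le1$. Take finitely many times, any two at least $1$ apart, at which $\|\phi(t)\|_{L^6}\ge\eta$. Let $\Z$ be the set of corresponding points from Lemma \ref{low}. Put
\[
W=16/\mu,\qquad r_*=W^{250},\qquad N_*=9W^{290}.
\]
By decreasing $c$ in Lemma \ref{low}, we may assume that $W$ exceeds any given absolute constant.

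A nonempty set $\Y\subset\Z$ is a \emph{cell of weight} $\Psi\in[\mu,8]$ if there are $g\in\G$ and $r>0$ with
\[
\Gamma(g)\le(8/\Psi)^{40},\qquad\operatorname{diam}_g\Y\le r/2,\qquad\kappa^{-1/4}\Phi_g(z,r)\le\Psi\ \text{ for all }z\in\Y .
\]
The whole set $\Z$ is a cell of weight $8$, with $g=g_0$ and $r$ large.

\begin{prop}\label{count}
There is an absolute constant $s$ such that a cell of weight $\Psi$ has at most $2N_*(\Psi/\mu)^s$ points.
\end{prop}

\begin{proof}
We will choose a small absolute constant $\epsilon>0$, and then $s$. Arguing by induction, assume the claim for all weights at most $(1-\epsilon)\Psi$. This assumption is vacuous when $(1-\epsilon)\Psi<\mu$.

Let $\Y$ be a cell of weight $\Psi$, and put $\Phi_*=\kappa^{1/4}\Psi$. By \eqref{gam},
\[
\Gamma\le W^{40},\qquad\Phi_*\ge W^{-11}.
\]
So at radii at least $W^{160}$, the error in Lemma \ref{mono} is at most $\epsilon\Phi_*$. Because the times are separated, a $g$-ball of radius $4r_*$ contains at most $N_*$ points of $\Z$. We may therefore assume $r>r_*$.

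Let $r_1$ be the least radius in $[r_*,r]$ for which some $o\in\Y$ has
\[
\Phi_g(o,r_1)\ge(1-\epsilon)\Phi_* ,
\]
and fix such a point $o$. If there is no such radius, let $r_1=r$ and take any $o\in\Y$.

{\bf Step 1.} {\it Points in $B_g(o,4r_1)$.}

If $r_1=r_*$, there are at most $N_*$ of them. Otherwise, by continuity, $\Phi_g(z,r_1)\le(1-\epsilon)\Phi_*$ for all $z\in\Y$. Lemma \ref{low} then shows that $(1-\epsilon)\Psi\ge\mu$. Split the points into at most $C_1$ sets of $g$-diameter at most $r_1/2$. Each set is a cell of weight $(1-\epsilon)\Psi$. Provided that
\begin{equation}\label{s1}
C_1(1-\epsilon)^s\le\tfrac12 ,
\end{equation}
in both cases the ball contains at most $N_*(\Psi/\mu)^s$ points of $\Y$.

{\bf Step 2.} {\it Points outside $B_g(o,4r_1)$.}

If there are any, then $r_1<r$, and Lemma \ref{mono} gives $\iint_{2r_1\le h\le r}\Q/h\le2\epsilon\Phi_*$. Let $\epsilon_k\Phi_*$ be the part of this integral over $\{2^{k-1}\le h\le2^{k+2}\}$. Then
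\[
\sum_k\epsilon_k\le6\epsilon .
\]
Put $K=K_k=\min(\epsilon_k^{-1/36},W^5)$. For small $\epsilon$ we have $K\ge K_0$ and $K^{-1/5}\le1-\epsilon$.

Let $z_*\in\Y$ have $R=h(z_*)\in[2^k,2^{k+1})$ and $R>4r_1$. Since $R\le r/2$, the ball $B_g(z_*,R/2)$ lies in the region defining $\epsilon_k$. This gives the second condition in \eqref{hyp}. Also $\rho=K^{-18}R\ge W^{160}$. This gives the third condition and, by Lemma \ref{mono}, the first.

Proposition \ref{key} now provides $g'$ and $r'$, with
\[
\Gamma(g')\le K^8\Gamma\le W^{80},\qquad r'\ge K^{-26}R\ge W^{120}.
\]
So Lemma \ref{low} applies to $\Phi_{g'}(z_*,r')$. As $\kappa'\le1$, it yields
\[
\Psi':=K^{-1/5}\Psi\ge\mu .
\]
This rules out $K=W^5$. Hence $K_k^{-36}=\epsilon_k$ for every shell $\{2^k\le h<2^{k+1}\}$ that contains one of the points under consideration.

Split the points of such a shell into $O(K^{136})$ sets of $g$-diameter at most $K^{-34}2^{k-1}$, and choose $z_*$ in each set. The set has $g'$-diameter at most $r'/2$, and $\Gamma(g')\le(8/\Psi')^{40}$. It is therefore a cell of weight $\Psi'$. For $s\ge860$, the induction hypothesis bounds the number of points outside $B_g(o,4r_1)$ by
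\[
C\sum_kK_k^{136-s/5}\cdot2N_*(\Psi/\mu)^s\le12C\epsilon\,N_*(\Psi/\mu)^s ,
\]
where the sum runs over the occupied shells.

Choose $\epsilon$ so small that also $12C\epsilon\le1$. Then choose $s\ge860$ satisfying \eqref{s1}. Adding the two steps closes the induction.
\end{proof}

Applied to $\Z$, the proposition gives $\#\Z\les\eta^{-q_0}$ with $q_0=42(290+s)$. Treating even and odd $n$ separately, we see that $\sup_{[n,n+1]}\|\phi(t)\|_{L^6}>\eta$ for at most $C\eta^{-q_0}$ integers $n$. Since $\|\phi(t)\|_{L^6}\les1$, this proves \eqref{str} with $q=q_0+1$ for smooth solutions. The general case follows by approximation and Fatou's lemma.

The bound \eqref{str} implies $\|\phi(t)\|_{L^6}\to0$. Interpolation with the $L^2$ bound gives the decay in $L^p$ for $2<p<6$. Finally,
\[
\|E^{cf}\|_{L^2}\les\|J_0\|_{L^{6/5}}\le\|\phi\|_{L^3}\|D_0\phi\|_{L^2}\to0 .
\]

\subsection{Decay of the Maxwell field}
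By time reversal, we consider only $t\to+\infty$. For $f\in L^2$, let $I=\sup_{x,\lambda}\lambda^{3/2}|e^{\lambda^2\Delta}f(x)|$. The formula $|\nabla|^{-1}f=c\int_0^\infty e^{\lambda^2\Delta}f\,d\lambda$ gives
\[
||\nabla|^{-1}f|\les I^{2/3}(\mathrm Mf)^{1/3}.
\]
So it suffices to show that, for any $z_n=(t_n,x_n)$ with $t_n\to\infty$ and any $\lambda_n>0$, the fields
\[
F_n(s,y)=\lambda_n^{3/2}F(t_n+\lambda_ns,\ x_n+\lambda_ny)
\]
satisfy $F_n(0)\rightharpoonup0$ in $L^2$.

The current of $F_n(s)$ has $L^{6/5}$ norm at most a constant times $\|\phi(t_n+\lambda_ns)\|_{L^3}$. This is bounded, and by the decay just proved it tends to zero in measure on bounded intervals of $s$. Along a subsequence, therefore, $F_n(s)\rightharpoonup G(s)$ locally uniformly in $s$, where $G$ is a source free Maxwell field of finite energy. We must show that $G=0$. Passing to a further subsequence, there are two cases.

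{\bf Case 1:} $t_n/\lambda_n\to s_0<\infty$. Then $\lambda_n\to\infty$. The field $F_n(-t_n/\lambda_n)$ is a translated dilate of the fixed field $F(0)$, so it tends weakly to zero. Thus $G(-s_0)=0$, and $G=0$.

{\bf Case 2:} $t_n/\lambda_n\to\infty$. Then $\lambda_n/|z_n|\to0$. Take $g=g_0$ and $o=0$. Lemma \ref{mono} gives $\iint_{h\ge2}\Q/h<\infty$. Hence \eqref{hyp} holds at $z_*=z_n$ with $\Phi_*=8$ and $K=K_n$, provided $K_n\to\infty$ slowly enough. Proposition \ref{key} then gives $g_n$ and $r_n$ with
\[
\Phi_{g_n}(z_n,r_n)\to0,\qquad(1+\lambda_n)\Gamma(g_n)/r_n\to0,
\]
again if $K_n$ grows slowly enough. By Lemma \ref{mor}, with $\varrho$ any fixed multiple of $\lambda_n$, we get $\T[F_n](U_n,U_n)\to0$ in $L^1_{loc}$.

We may assume that $U_n\to U=(1,v)$ with $|v|\le1$. Weak lower semicontinuity gives $\T[G](U,U)=0$. If $|v|<1$, this says that $G=0$.

If $|v|=1$, it says that $G(U,\mathsf e)=0$ for all spatial vectors $\mathsf e\perp v$. The spatial Fourier transform of $G$ is a sum of two waves $e^{\pm i|\xi|s}\,k\wedge\mathsf a$, where $k=(\pm|\xi|,\xi)$ and $k\cdot\mathsf a=0$. Each wave satisfies the same condition as $G$. For almost every $\xi$ we have $k\cdot U\ne0$, so we can add a multiple of $k$ to $\mathsf a$ to arrange $\mathsf a\cdot U=0$. The condition then gives $\mathsf a\cdot\mathsf e=0$, so $\mathsf a$ is parallel to $U$. Now $k\cdot\mathsf a=0$ forces $\mathsf a=0$. Hence $G=0$, and Theorem \ref{large} is proved.

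\section{Proof of Theorem \ref{sharp}}

Constants now depend on $\mathcal M_0$ and $\gamma_0$. Put
\[
w=x/t,\qquad N=\ve_0t^{-3/2}\tau^\delta,\qquad\delta=1/48 .
\]
In $\D^+$ we have $t\le\tau^2$, so $Y\le\tau$ and $Y^2\le t$. If $D_\tau$ is the covariant derivative along $z/\tau$, then
\begin{equation}\label{frame}
D_j=\uD_j-w_jD_0,\qquad D_\tau=Y^{-1}D_0+\tau^{-1}w^jD_{\Omega_{0j}} .
\end{equation}
The rotations are bounded combinations of the boosts. Since $|F(\Omega,\p_\mu)|\les t\tau^{-2}\le1$ by \eqref{fwy}, we also have
\begin{equation}\label{comm}
|[D_\Omega,D_\mu]f|\les|f|+|Df| .
\end{equation}

\subsection{Sobolev inequalities}
Parametrize $\Hy_\tau$ by the ball $|x|\le(\tau^2-1)/2$. Given $(t,x)\in\Hy_\tau$, let $B$ be the intersection of this ball with $B(x,t/4)$. It is convex, it contains a ball of radius $\approx t$, and the time coordinate is $\approx t$ on it. Write $\|f\|_p=(t^{-3}\int_B|f|^p)^{1/p}$. By Kato's inequality and scaling,
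\begin{equation}\label{sob}
\|f\|_6\les\|f\|_2+\|D_\Omega f\|_2,\qquad
\|f\|_\infty\les\min\big(\|f\|_6^{1/2}\,S^{1/2},\ \|f\|_2^{1/4}\,S^{3/4}\big),
\end{equation}
where $S=\|f\|_6+\|D_\Omega f\|_6$.

\begin{lemma}\label{pt}
In $\D^+$ we have
\[
|\phi|+Y^{-1}|D\phi|\les Y^{-1/2}N,\qquad|D_\Omega\phi|\les t^{1/2}N .
\]
\end{lemma}

\begin{proof}
For $k\le2$, the bounds \eqref{fwy} and \eqref{frame} give
\[
\|D_Z^k\phi\|_2\les N,\qquad\|DD_Z^k\phi\|_2\les YN,\qquad\|D_\Omega D_Z^k\phi\|_2\les tN .
\]
Use the first inequality in \eqref{sob}, together with \eqref{comm} for $f=\phi$ and $f=D_\Omega\phi$. This gives
\begin{equation}\label{six}
\|\phi\|_6+\|D_Z\phi\|_6\les N,\qquad\|D_\Omega D\phi\|_6\les YN,\qquad\|D_\Omega^2\phi\|_6\les tN .
\end{equation}
The bounds for $D\phi$ and $D_\Omega\phi$ now follow from \eqref{sob}.

By \eqref{frame}, the scalar equation can be written as
\[
\phi=-Y^{-2}D_0^2\phi+\sum_j\big(\uD_jD_j\phi-w_j\uD_jD_0\phi-iw_jF_{0j}\phi\big).
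\]
Since $t^{-1}$ and $\tau^{-2}$ are at most $Y^{-2}$,
\begin{equation}\label{gain}
|\phi|\les Y^{-2}\big(|D_0^2\phi|+|D_\Omega D\phi|+|\phi|\big).
\end{equation}
Hence $\|\phi\|_2\les Y^{-2}N$, and \eqref{sob} gives $|\phi|\les Y^{-1/2}N$.
\end{proof}

\subsection{The equation along a ray}
Write $z=\tau y$ with $y\in\mathbb H^3$, so that $Y=y^0$. Put $\psi=\tau^{3/2}\phi$. The scalar equation becomes
\[
D_\tau^2\psi+\psi=\tau^{-2}(\Delta_A+\tfrac34)\psi,
\]
where $\Delta_A=\sum_jD_{\Omega_{0j}}^2-\sum_{i<j}D_{\Omega_{ij}}^2$ is the covariant Laplacian of $\mathbb H^3$. The functions $u_\pm=\frac12e^{\mp i\tau}(\psi\mp iD_\tau\psi)$ therefore satisfy
\begin{equation}\label{ode}
D_\tau u_\pm=\mp\tfrac i2e^{\mp i\tau}\tau^{-2}(\Delta_A+\tfrac34)\psi .
\end{equation}

Fix $y_*\in\mathbb H^3$, with $Y=y_*^0$ and $\tau_1=25Y^{12}$. Let $\varrho$ be the hyperbolic distance from $y_*$, and let $\mathcal B=\{\varrho\le1/5\}$. For $\tau\ge\tau_1$, the set $\tau\mathcal B$ lies in the set $B$ attached to $\tau y_*$.

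On $\mathcal B$ the hyperbolic measure is comparable to $Y^2t^{-3}dx$, and $|D_\varrho f|\les|D_\Omega f|$. Moreover $D_\tau\psi=\tau^{3/2}(y^\mu D_\mu\phi+\frac3{2\tau}\phi)$, where $|y^\mu|+|\Omega y^\mu|\les Y$. So \eqref{fwy} and \eqref{six} give
\begin{equation}\label{ball}
\|u_\pm\|_{L^6(\mathcal B)}+\|D_\varrho u_\pm\|_{L^6(\mathcal B)}+\|(\Delta_A+\tfrac34)\psi\|_{L^2(\mathcal B)}\les\ve_0Y\tau^\delta .
\end{equation}

On $[\tau_1,\infty)\times\mathcal B$, choose the gauge obtained by parallel transport from $\tau_1y_*$, first along the ray and then along the geodesics issuing from $y_*$. In this gauge $A(\p_\varrho)=0$, and $A_\tau:=A(\p_\tau)$ vanishes on the ray. Since
\[
|\p_\varrho A_\tau|=|F(\p_\varrho,\p_\tau)|\les\tau|{}^\natural F|\les\tau^{-1},
\]
we get $|A_\tau|\les\varrho/\tau$. On the ray, the new scalar field is $e^{i\vartheta}$ times the old one.

Let $\ell=\tau^{-1/2}$. Let $\zeta(\tau,\cdot)$ be a smooth bump of integral $1$, supported in $\{\varrho\le\ell\}$, with $|\zeta|+\tau|\p_\tau\zeta|\les\ell^{-3}$. Integration along geodesics gives
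\begin{equation}\label{osc}
\ell^{-3}\int_{\varrho\le\ell}|u_\pm-u_\pm(\tau,y_*)|\les\int_{\varrho\le\ell}\varrho^{-2}|\p_\varrho u_\pm|\les\ell^{1/2}\ve_0Y\tau^\delta .
\end{equation}
Because $\int\p_\tau\zeta=0$,
\[
\frac d{d\tau}\int\zeta u_\pm=\int\p_\tau\zeta\,\big(u_\pm-u_\pm(\tau,y_*)\big)-i\int\zeta A_\tau u_\pm+\int\zeta D_\tau u_\pm .
\]
By \eqref{ode}--\eqref{osc} and H\"older's inequality, the right side is
\[
\les\ve_0Y\tau^\delta\big(\tau^{-1}\ell^{1/2}+\tau^{-2}\ell^{-3/2}\big)\les\ve_0Y\tau^{-5/4+\delta}.
\]
Integrating, and using \eqref{osc} once more, we find limits $a_\pm(y_*)$ with
\begin{equation}\label{lim}
|u_\pm(\tau,y_*)-a_\pm(y_*)|\les\ve_0Y\tau^{-11/48}\qquad(\tau\ge\tau_1).
\end{equation}
At $\tau=\tau_1$, Lemma \ref{pt} and \eqref{frame} give $|u_\pm|\les\ve_0Y^{-2}\tau_1^\delta\les\ve_0Y^{-7/4}$. The right side of \eqref{lim} is also $\les\ve_0Y^{-7/4}$. Hence
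\[
|u_\pm|+|a_\pm|\les\ve_0Y^{-7/4}\qquad(\tau\ge\tau_1).
\]
This proves part (2). The functions $a_\pm$ are continuous because the convergence is locally uniform.

For part (1), we claim that throughout $\D^+$
\begin{equation}\label{fin}
|\phi|+Y^{-1}|D_0\phi|+|\uD\phi|\les\ve_0t^{-3/2}Y^{-1/4}.
\end{equation}
The bound on $\uD\phi$ follows from Lemma \ref{pt}, since $\tau^\delta\le t^{1/4}$. If $\tau\le\tau_1$, so do the other two bounds, since then $\tau^\delta\les Y^{1/4}$. If $\tau\ge\tau_1$, the bound on $u_\pm$ controls $\phi$ and $D_\tau\phi$. In that case \eqref{frame} gives the bound on $D_0\phi$, because $\tau^{-1}|D_\Omega\phi|\les(Y/\tau)^{1/2}N\les\ve_0t^{-3/2}Y^{-1/4}$.

By \eqref{frame}, we have $|\slashed D\phi|\les|\uD\phi|$, $|D_L\phi|\les Y^{-2}|D_0\phi|+|\uD\phi|$ and $|D_{\underline L}\phi|\les|D_0\phi|+|\uD\phi|$. So \eqref{fin}, with the exterior bound quoted from \cite{FWY}, proves part (1).

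\subsection{Optimality}
Suppose that $a_\pm\equiv0$. We first show that $\E[\phi](\tau)\to0$.

By \eqref{fwy}, $\int_{\Hy_\tau}\tau^{-2}|D_\Omega\phi|^2dx\to0$, which disposes of $\uD\phi$. On the part of $\Hy_\tau$ where $Y\ge\tau^{1/24}$, the bounds \eqref{gain} and \eqref{fwy} give
\[
\int\big(|\phi|^2+Y^{-2}|D_0\phi|^2\big)dx\les\tau^{-1/12+2\delta}=\tau^{-1/24}.
\]
The remaining part has volume $\les\tau^{3+1/8}$, and \eqref{lim} applies on it when $\tau$ is large. So on that part
\[
\int\big(|\phi|^2+|D_\tau\phi|^2\big)dx\les\tau^{1/8+1/12-11/24}=\tau^{-1/4}.
\]
In view of \eqref{frame}, $\E[\phi](\tau)\to0$.

The divergence of the scalar energy current is $O(|F||\phi||D\phi|)$. We have $|F|\les\tau^{-2}$ and $dt\,dx=Y^{-1}d\tau\,dx$, and the flux into $\D^+$ through the cone $t-r=1$ is nonnegative. Thus, for $\tau<\tau'$,
\[
\E[\phi](\tau)\le\E[\phi](\tau')+C\int_\tau^{\tau'}s^{-2}\,\E[\phi](s)\,ds .
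\]
Apply Gronwall's inequality and let $\tau'\to\infty$. This gives $\phi=0$ in $\D^+$.

If instead $(a_+,a_-)(y)\ne0$ for some $y$, then part (2) gives $\limsup_{\tau\to\infty}\tau^{3/2}|\phi(\tau y)|>0$. This proves part (3), and completes the proofs of Theorems \ref{sharp} and \ref{thm1}.

\end{document}
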